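\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\newcommand{\M}{\mathcal M}\newcommand{\N}{\mathcal N}\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}\newcommand{\Sp}{\mathcal S}\newcommand{\Pl}{\mathcal P}
\newcommand{\V}{\mathcal V}\newcommand{\KK}{\mathbf K}\newcommand{\HH}{\mathbf H}
\newcommand{\W}{\mathsf W}\newcommand{\He}{\mathsf H}\newcommand{\Op}{\mathsf O}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\TT}{\mathbb T}
\newcommand{\s}{\mathbf s}\newcommand{\Xb}{\overline X}\newcommand{\Lb}{\overline\Lambda}
\DeclareMathOperator*{\Res}{Res}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\End}{End}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
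\numberwithin{equation}{section}

\title[$S$-duality and the Verlinde formula at rational level]{$S$-duality and the equivariant Verlinde formula at rational level for rank $2$ Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We construct a mirror transform on the $\mathrm{Jac}[2]$-invariant equivariant $K$-theory of the moduli space of rank $2$ Higgs bundles of odd degree on a curve. It preserves equivariant Euler characteristics and exchanges tautological classes with Hecke transforms of the Hitchin section. Together with the determinant line bundle, it extends Mukai's modular symmetry from the smooth Hitchin fibres to the whole moduli space. We deduce an equivariant Verlinde formula at rational level. The proof identifies the $K$-theory with the first cohomology of a vector bundle on a compactified Markov cubic surface.
\end{abstract}
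\maketitle

\section{Introduction}
Fix a smooth projective complex curve $C$ of genus $g\ge2$, write $K$ for its canonical bundle, and put $d=3g-3$. Let $\M$ be the moduli space of stable trace-free Higgs bundles $(E,\Phi)$ of rank $2$ with fixed determinant of degree $1$. The torus $\TT=\CC^*$ scales $\Phi$. We write $t$ for its standard character and set $\tau=t^{-1}$, $\kappa=\tau^{1/2}$. Let $L$ be the determinant class of level one, so that $L^2$ is the ample generator of $\mathrm{Pic}\,\M$.

For even $k>0$, the equivariant Euler characteristic $\chi_t(L^k)$ is given by the \textit{equivariant Verlinde formula}, a sum over the roots of a Bethe equation. This formula was found by Gukov and Pei \cite{GP} and established in \cite{AGP,HL} using \cite{TW}. Trapeznikova \cite{Tr}, extending \cite{ChHSz}, obtained residue versions for parabolic Higgs bundles of ranks $2$ and $3$ with tautological insertions, and asked what these Euler characteristics become under mirror symmetry.

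On a smooth Hitchin fibre the answer is due to Mukai \cite{Mu1,Mu2}. The Fourier--Mukai transform and $L$ generate an action of the modular group, and the mirror of $L^k$ is a vector bundle of level $-1/k$. A mirror-symmetric Verlinde formula must therefore allow rational levels. However, $\chi_t$ localizes to the nilpotent cone, while the mirror equivalence \cite{HT,KW,DP,PT} is, to our knowledge, available only over reduced spectral curves \cite{Ar,To}. The closest global result is that of Hausel, Mellit and Pei \cite{HMP}, who matched the equivariant indices of a family of mirror branes in rank $2$; see also \cite{HH}. Without the torus action, there is a mirror isomorphism in topological $K$-theory \cite{GS} and an $\mathfrak{sl}_2$-action on cohomology \cite{HMMS}.

In this paper we construct the modular symmetry in equivariant $K$-theory and compute its matrix coefficients. Let $\Gamma=\mathrm{Jac}(C)[2]$. Let $\KK_0$ be the $\Gamma$-invariant part of the topological $K$-theory $K^*_\TT(\M)\otimes_{\ZZ[t^{\pm1}]}\CC[\kappa^{\pm1}]$, and let $\KK_1=L\cdot\KK_0$ be its twisted version. We use the following objects, defined in \S\ref{S:higgs}:
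\begin{itemize}
\item the $j$-th external power $\W_j$ of the universal bundle;
\item the Hecke operator $\He$ at a moving point of $C$;
\item the $j$-fold Hecke transform $\He_j$ of the Hitchin section.
\end{itemize}
The classes $\W_j$ and $\He_j$ have coefficients in $H^*(C^j)$. Finally, let the braid group $B_3=\langle T,U\mid TUT=UTU\rangle$ act on $\ZZ^2$ by $T(q,p)=(q,p+q)$ and $U(q,p)=(q-p,p)$. The stabilizer of $(1,0)$ modulo $2$ is the subgroup $B_3^0=\langle T^2,U\rangle$ of index $3$.

\begin{theorem}\label{thm:S}
There is a unique $\CC[\kappa^{\pm1}]$-linear automorphism $S$ of $\KK_1$ such that $S^2=(-\tau)^{g-1}$ and, for $0\le j\le 2g-2$,
\begin{equation}\label{eq:WH}
S\,\W_j=2^{-g}\tau^{2g-2}\,\He_j\quad(j\text{ odd}),\qquad
S(L^{-1}\W_j)=\tau^{g-1}\,\He^j(L)\quad(j\text{ even}).
\end{equation}
It has the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=2pc]
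\item $\chi_t(SF\cdot S^{-1}G)=\chi_t(F\cdot G)$ for all $F,G\in\KK_1$.
\item The assignment $T^2\mapsto L^2$, $U\mapsto L^{-1}SL^{-1}$ defines an action of $B_3^0$ on $\KK_0$.
\item Let $\theta$ be the restriction of $c_1(L)$ to a smooth Hitchin fibre. On restricted Chern characters, $S$ induces Mukai's transform $\theta^i/i!\mapsto(-1)^i\theta^{d-i}/(d-i)!$.
\end{enumerate}
\end{theorem}

Let $p,q>0$ be coprime, with $p$ even. There is a unique word $\gamma=\gamma_1\cdots\gamma_m$ in the letters $T,U^{-1}$ with $\gamma_m=T$ and $\gamma(1,0)=(q,p)$. We call
$$\V_{p/q}:=\gamma\cdot\mathcal O_\M\in\KK_0$$
the \textit{class of level $p/q$}. We have $\V_{p/1}=L^p$. By (iii), $\V_{p/q}$ restricts on smooth fibres to $q^de^{p\theta/q}$, the Chern character of a simple semihomogeneous bundle of slope $p/q$.

\begin{theorem}\label{thm:V}
Start from the matrices
\begin{equation}\label{eq:AB}
A=\begin{pmatrix}\kappa a&a^2-1\\1&\kappa^{-1}a\end{pmatrix},\qquad
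B=\begin{pmatrix}\kappa^{-1}&(\tau^{-1}-1)a\\0&\kappa\end{pmatrix}.
\end{equation}
Apply the moves $\gamma_1,\dots,\gamma_m$ in this order, where $T$ is $(A,B)\mapsto(A,BA)$ and $U^{-1}$ is $(A,B)\mapsto(AB,B)$, and call the result $(A',B')$. Then
$$\chi_t(\V_{p/q})=\sum_{a:\;B'_{12}(a)=0}(\kappa B'_{11})^g\left(\frac{\tau\,\partial_aB'_{12}}{(1-\tau)(1+\tau)^3\,(A'_{12})^2}\right)^{g-1}.$$
\end{theorem}

Here $\kappa B'_{11}=\pm1$ at every root. For $q=1$, the equation $B'_{12}=0$ is the Bethe equation, and we recover the equivariant Verlinde formula. The first level that the modular symmetry does not reduce to an integer level is $8/3$. For $g=2$ one finds
$$(1-\tau^2)^3\chi_t(\V_{8/3})=36\tau^{-1}+315+767\tau+705\tau^2+225\tau^3 .$$
The coefficients add up to $2^g8^d$, the number of theta functions of level $8/3$ on a smooth fibre. Corollary \ref{cor:coeff} extends the formula to tautological insertions.

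\medskip\noindent\textbf{Organization of the paper and our approach.}
In \S\ref{S:higgs} we describe the tautological and Hecke classes on $\M$. In \S\ref{S:cubic} we turn to the character variety of a punctured torus, a cubic surface on which $B_3$ acts. We construct a vector bundle $\E$ on its compactification and compute the cohomology of $\E$. In \S\ref{S:dict} we represent tautological classes by principal parts of sections of $\E$ along curves, and show that $\chi_t$ becomes the Serre duality pairing. A dimension count then identifies the localized $K$-theory with a summand of $H^1(\E)$ (Theorem \ref{thm:iso}). Both main theorems are deduced from this in \S\ref{S:proofs}.

\medskip\noindent\textbf{Further remarks.}
The cubic surface and its modular symmetry are known from the double affine Hecke algebra \cite{Ob} and from $K$-theoretic Coulomb branches \cite{AS}. The bundle $\E$ is modelled on the state spaces of Rozansky--Witten theory \cite{RW}; a similar bundle on Hilbert schemes appears in \cite{CDP}. The bound $j\le2g-2$ is a weight window of the kind used in \cite{PT}. Sums resembling that of Theorem \ref{thm:V} occur in March\'e's work on TQFT signatures \cite{Ma}.

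Our results concern rank $2$ without parabolic points, and the $\Gamma$-invariant part, which is common to the $\mathrm{SL}_2$ and $\mathrm{PGL}_2$ moduli spaces. They are statements in $K$-theory. We do not construct a derived equivalence, and we do not prove that $\V_{p/q}$ is the class of a vector bundle.

\section{Tautological classes and Hecke operators}\label{S:higgs}

\subsection{The fixed locus}
We recall the following from \cite{Hi,Ha}. The fixed locus $\M^\TT$ consists of the moduli space $\N$ of stable bundles and of components $\F_n$, for $n=1,3,\dots,2g-3$. On $\F_n$ we have $E=L_1\oplus L_2$ with $\deg L_1-\deg L_2=n$ and $\Phi\colon L_1\to L_2K$. The divisor of $\Phi$ makes $\F_n$ an \'etale $\Gamma$-cover of $\Sym^{2g-2-n}C$. The attracting set $\M_n$ of $\F_n$ is an affine bundle over $\F_n$, and consists of the Higgs bundles whose underlying bundle has a destabilizing line subbundle $L_1$ with $\deg L_1-\deg E/L_1=n$. With $\M_0=T^*\N$, the unions $\M_{\le n}$ are open.

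Let $\Bbbk$ be an algebraic closure of $\CC(\kappa)$, and set $\KK=H^*(\M^\TT,\Bbbk)^\Gamma$. We identify an equivariant $K$-class with the restriction of its Chern character to $\M^\TT$. Then $\KK_0$ and $\KK_1$ are lattices in $\KK$. Localization defines $\chi_t\colon\KK\to\Bbbk$, and the form $\chi_t(FG)$ is nondegenerate by Poincar\'e duality on $\M^\TT$.

The group $\Gamma$ acts trivially on $H^*(\N)$, which has dimension $g4^{g-1}$. Moreover $\dim H^*(\Sym^jC)=\sum_{i\le j}\binom{2g}{i}(j-i+1)$. Summing over odd $j\le2g-3$ gives
\begin{equation}\label{eq:dim}
\dim\KK=g4^{g-1}+\sum_{i=0}^{2g}\binom{2g}{i}\Big\lfloor\frac{(2g-1-i)^2}{4}\Big\rfloor=4^{g-1}\Big(g^2-\frac g2+\frac12\Big).
\end{equation}

\subsection{Tautological classes}
Let $\omega\in H^2(C)$ be the point class and $e_1,\dots,e_{2g}$ a symplectic basis of $H^1(C)$. Let $J=H^*(\mathrm{Jac}\,C)$ be the exterior algebra on $\psi_1,\dots,\psi_{2g}$, and put
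$$\psi=\sum_i\psi_ie_i,\qquad\vartheta=-2\sum_{i\le g}\psi_i\psi_{i+g},\qquad\hat y=y+\psi+\tfrac n2\,\omega,\qquad x=e^y .$$
Thus $\psi^2=\vartheta\omega$ and $\int_Je^{c\vartheta}=(-2c)^g$.

For a family $E$ of rank $2$ bundles on $C$, we write formally
$$-\tfrac14c_2(\End E)=\hat y^2=y^2+2y\psi+(ny+\vartheta)\omega .$$
Every power series in $y^2$, $y\psi_i$ and $ny+\vartheta$ then defines a characteristic class. On a split family it is evaluated at $\hat y=\frac12c_1(L_1L_2^{-1})$. In particular, on $\F_n$ we substitute $x=\kappa^{-1}e^{-\xi/2}$ and $\psi_i=-\xi_i/2$, where $\xi+\sum\xi_ie_i+(2g-2-n)\omega$ is the class of the universal divisor.

The determinant class is $L=\exp(-\int_C\hat y^2)=x^{-n}e^{-\vartheta}$. The normalized Chern character of the universal bundle is
$$\W=e^{\hat y}+e^{-\hat y}=W_0+\textstyle\sum_iW_ie_i+W_\omega\,\omega,$$
where $W_0=2\cosh y$, $W_i=2\psi_i\sinh y$ and $W_\omega=n\sinh y+\vartheta\cosh y$. Set $\W_j=\W^{\boxtimes j}$.

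\medskip\noindent\textbf{Notation:} Let $R=\bigoplus_jR_j$ be the $\Bbbk$-algebra generated by $W_0,W_i,W_\omega$, where $R_j$ is spanned by the products of $j$ generators. An element of $L^kR_j$ has \textit{length} $j$ and \textit{weight} $k+j\in\ZZ/2$. We regard it both as a $J$-valued function of $(x,n)$ and as a class in $\KK$.

\begin{lemma}\label{lem:span}
\begin{enumerate}[label=(\roman*),leftmargin=2pc]
\item The spaces $R_j$ with $j\le2g-2$ even span $H^*(\N)$.
\item Fix $w\in\ZZ/2$ and $k_0\in\ZZ$. The spaces $L^kR_j$ of weight $w$ with $k\ge k_0$ and $j\le2g-3$ span $\KK$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By \cite{KN,ST}, $H^*(\N)$ is spanned by the classes $(ny+\vartheta)^r(y^2)^s(y^2\vartheta)^m\sigma$, where $\sigma$ is a primitive polynomial of degree $l$ in the $y\psi_i$ and $r+s+m<g-l$. Up to scalars, the lowest-degree terms of $W_\omega$, $W_0^2-4$ and $W_i$ are $ny+\vartheta$, $y^2$ and $y\psi_i$. So each of these classes is the lowest term of an element of length at most $r+2s+2m+l\le2g-2-l-r$. If $l+r$ is odd, we multiply this element by the unit $W_0$.

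(ii) The span is stable under $L^2$. This class has the single eigenvalue $1$ on $\N$ and $\kappa^{2n}$ on $\F_n$. Hence the span is a direct sum over the fixed components $\F$, and each summand is stable under the ample class $\ell=c_1(L^2|_\F)$. It therefore suffices to generate $H^*(\F)^\Gamma/(\ell)$, which vanishes in degrees above $\dim\F$ by the hard Lefschetz theorem.

On $\F_n$ we have $\ell=n\xi+\sum\xi_i\xi_{i+g}$, so the quotient is spanned by products of at most $2g-3$ classes $\xi_i$. On $\N$ it is spanned by products of $(y^2)^s$ and $l$ classes $y\psi_i$ with $4s+3l\le d$; then $2s+l\le\lfloor d/2\rfloor\le2g-3$. All of these are lowest terms of elements of length at most $2g-3$. Multiplying by the unit $L^k$, with $k\ge k_0$ of suitable parity, gives the required weight.
\end{proof}

\subsection{The residue formula}
A prime on a function of $x$ denotes $\partial_y$. Put
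$$\varphi=\frac{\tau x^2-1}{x^2-\tau},\qquad\Delta=(1-\tau)(1-x^2)(1-x^{-2})(1-\tau x^2)(1-\tau x^{-2}).$$
For $G\in L^kR$ define
\begin{equation}\label{eq:Om}
\Omega_G=-\Delta^{1-g}\sum_{n>0\text{ odd}}\varphi^n\int_JG(x,n)\,e^{\vartheta\varphi'/\varphi}\;\frac{dx}{x}.
\end{equation}
Each series $\sum n^i(\varphi x^{-k})^n$ is summed as a rational function of $\varphi x^{-k}$. This rational function vanishes at $0$ and at $\infty$. The following is the non-parabolic counterpart of the rank $2$ formula of \cite{Tr}.

\begin{proposition}\label{prop:res}
$\chi_t(G)$ is the sum of the residues of $\Omega_G$ at $x=1,\kappa,\kappa^{-1}$.
\end{proposition}
\begin{proof}
Both sides are invariant under the action of $\mathrm{Sp}_{2g}$ on the $\psi_i$. The invariants of $R$ are generated by $W_0$, $\int_C\W$ and $\int_C\W^2$. So it is enough to treat generating series $G=f(y)\exp\int_CQ(\hat y)$ with $f$ and $Q$ even. For these,
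$$\Omega_G=\frac{f\cdot(-2\beta'/\beta)^g}{\Delta^{g-1}(\beta-\beta^{-1})}\,dy,\qquad\beta=\varphi\,e^{Q'/2}.$$
Write $t=e^u$. We use the equivariant integration formula of \cite[\S3]{ChHSz}, multiplied by $|\Gamma|$ and with its variable replaced by $2y$. It states that the equivariant integral of $G$ over $\M$ is the sum of the residues at $y=0,\pm u/2$ of the same expression, with $\varphi$ and $\Delta$ replaced by
$$\varphi_0=\frac{2y-u}{2y+u},\qquad\Delta_0=-4y^2u(u^2-4y^2).$$
Now $T\M=-\pi_!\End_0E+t\,\pi_!(\End_0E\otimes K)$. By Grothendieck--Riemann--Roch, $\mathrm{Td}(\M)=(\Delta_0/\Delta)^{g-1}\exp\int_CQ_0(\hat y)$ with $e^{Q_0'/2}=\varphi/\varphi_0$. Applying the integration formula to $G\cdot\mathrm{Td}(\M)$ gives the result.
\end{proof}

\subsection{Hecke operators}
Let $(E,\Phi)$ be a family of Higgs bundles. A point $c\in C$ and a quotient line $E_c\to Q$, with kernel $Q_1$, define a subsheaf $E'\subset E$ of colength one. It is $\Phi$-invariant on the zero locus of a section of $t\,Q_1^{-1}QK$. For a characteristic class $G$ we set
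$$(\He G)(E)=\kappa^{-1}K^{1/2}\cdot\mathrm{pr}_!\big((1-\tau Q_1Q^{-1}K^{-1})\,G(E')\big),$$
where $\mathrm{pr}_!$ is the Riemann--Roch pushforward along the $\mathbb P^1$ of quotients. The result has coefficients in the cohomology $H^*(C)$ of the moving point $c$.

The class $\He G$ is a universal power series in $u$ and the components of $\hat y^2$, so it is determined by its values on split families. There we localize to $Q=L_1$ and $Q=L_2$. At these points $\hat y$ changes by $\mp\frac12$ times the diagonal class of $C\times C$. This gives
\begin{equation}\label{eq:He}
\He=\sum_\pm\rho\big(e^{\pm\hat y},\kappa e^{(1-g)\omega}\big)\,\exp\big(\pm(-\partial_n+\psi^*-\tfrac12\omega\partial_y)\big),\quad\rho(x,\kappa)=\frac{\kappa^{-1}x-\kappa x^{-1}}{x-x^{-1}} .
\end{equation}
Here $\psi^*$ is the even $H^*(C)$-linear derivation with $\psi^*\psi_i=-\frac12e_{i+g}$ and $\psi^*\psi_{i+g}=\frac12e_i$ for $i\le g$.

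Let $N$ be the degree operator on $J$, and let $(\vartheta,N-g,\vartheta^\dagger)$ be the Lefschetz $\mathfrak{sl}_2$-triple, so that $[\vartheta,\vartheta^\dagger]=N-g$. Direct calculation gives
\begin{equation}\label{eq:cliff}
[\vartheta,\psi^*]=\psi,\qquad\psi\psi^*=-\tfrac12N\omega,\qquad(\psi^*)^2=-\vartheta^\dagger\omega .
\end{equation}

Now let $E_0=K^{1/2}\oplus K^{-1/2}$ be the Hitchin section over $H^0(K^2)$, and let $j\le2g-3$ be odd. Consider the chains $E_0\supset E_1\supset\dots\supset E_j$ of $\Phi$-invariant subsheaves of successive colength one. Invariant line subsheaves of $E_0$ have degree at most $1-g<-j/2$, so $E_j$ is stable. Let $\Sigma_j$ be the $\Gamma$-cover of the space of chains on which $E_j$ is twisted to have the determinant of $\M$. It maps properly to $\M\times C^j$ and carries the Koszul virtual structure sheaf. We define $\He_j$ as the pushforward of this sheaf, multiplied by $(\kappa^{-1}K^{1/2})^{\boxtimes j}$. Localization on the Hitchin section gives
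\begin{equation}\label{eq:Hj}
\chi_t(G\cdot\He_j)=\frac{2^{2g}}{(1-\tau^2)^d}\,(\He^jG)\big|_{x=\kappa^{-1},\;n=2g-2,\;\psi=0}.
\end{equation}

\begin{lemma}\label{lem:gen}
The module $\KK_1$ is generated by the K\"unneth components of $\He_j$, for odd $j\le2g-3$, and of $L^{-1}\W_j$, for even $j\le2g-2$. It also contains the components of $\W_j$ for odd $j$ and of $\He^j(L)$ for even $j$.
\end{lemma}
\begin{proof}
On $\M$ we have $\W=\ch(E\otimes\det E^{-1/2})$ and $L=(\det\pi_!E)^{-1}(\det E_c)^{\chi(E)/2}$, with $\chi(E)$ odd. The same formula for $L$ holds for Hecke transforms, up to a factor from $H^*(C^j)$. Comparing the half-integral powers of $\det E_c$, and using $\det E_0=\mathcal O$, we see that all the listed classes lie in $\KK_1$.

Let $n=2g-2-j$, and let $D$ be the divisor of a chain. Since $E_j\supset K^{1/2}(-D)$, the image of $\Sigma_j$ misses $\M_{<n}$. A chain maps to $\M_n$ exactly when $L_1=K^{1/2}(-D)$ is saturated in $E_j$. In that case $E_0(-D)=L_1+\Phi(L_1K^{-1})$, the divisor of $L_1\to(E_j/L_1)K$ is $D$, and $E_0/E_j\cong\mathcal O_D$. These formulas recover the chain, in families, from a point of $\M_n$ and an ordering of $D$ (cf.\ \cite{HH}).

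Over $\M_{\le n}$ we therefore have $\Sigma_j=\M_n\times_{\Sym^jC}C^j$, which has the expected dimension $d+j$. The pushforward $H^*(C^j)\to H^*(\Sym^jC)$ is surjective. So on $\M_{\le n}$ the components of $\He_j$ generate all $\Gamma$-invariant classes supported on $\M_n$. We conclude by induction on $n$, starting from Lemma \ref{lem:span}(i) on $\M_0$.
\end{proof}

\section{A vector bundle on the cubic surface}\label{S:cubic}

\subsection{The surface and its symmetries}
We work over $\Bbbk$. Let $\mathbf c=\mathrm{diag}(\tau,\tau^{-1})$ and
$$Y=\{(A,B)\in\mathrm{SL}_2^2:\ ABA^{-1}B^{-1}=\mathbf c\}.$$
The identities $\tr A^{-1}\mathbf c=\tr A$ and $\tr\mathbf cB=\tr B$ allow us to write
$$A=\begin{pmatrix}\kappa a&a_+\\a_-&\kappa^{-1}a\end{pmatrix},\qquad B=\begin{pmatrix}\kappa^{-1}b&b_+\\b_-&\kappa b\end{pmatrix}.$$
The equations of $Y$ become
\begin{equation}\label{eq:Y}
a_+a_-=a^2-1,\qquad b_+b_-=b^2-1,\qquad ab+a_+b_-=\tau(ab+a_-b_+).
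\end{equation}
Let $\mathbb G_m$ act with weight $1$ on $a_-,b_-$ and weight $-1$ on $a_+,b_+$. By Fricke's theorem, the traces $(f_1,f_2,f_3)=(\tr A,\tr B,\tr AB)$ make $Y$ a $\mathbb G_m$-torsor over the smooth surface
$$X:\quad f_1^2+f_2^2+f_3^2-f_1f_2f_3=(\kappa+\kappa^{-1})^2 .$$
Let $\Pl$ be the line bundle on $X$ whose sections are the functions of weight $1$.

For $\varepsilon=\pm1$, the fibre $b=\varepsilon$ is the reduced union of two lines $f_3=\varepsilon\kappa^{\mp1}f_1$, on which $b_\mp=0$ respectively. Thus
$$\Lambda=\{b_-=0\},\qquad\Lambda'=\{b_+=0\}$$
are each a disjoint union of two lines. The same holds for $\{a_\pm=0\}$. By \eqref{eq:Y}, $a_-$ does not vanish on $\Lambda$, and $a_+$ does not vanish on $\Lambda'$.

The group $B_3$ acts on $Y$ by $T(A,B)=(A,BA)$ and $U(A,B)=(AB^{-1},B)$. Indeed, $TUT$ and $UTU$ are both equal to
$$S\colon(A,B)\mapsto(B^{-1},\mathbf c^{-1}A).$$
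The square $S^2$ is the element $-\tau\in\mathbb G_m$. Braids act on sections by pushforward, $\gamma v=(\gamma^{-1})^*v$.

We say that $v$ has \textit{type} $(m,w)\in(\ZZ/2)^2$ if the sign changes $B\mapsto-B$ and $A\mapsto-A$ act on it by $(-1)^m$ and $(-1)^w$. Braids permute the types through their action on $\ZZ^2$.

We also need the involution $\iota$ of $Y$ that fixes $a$ and $b$, exchanges $a_+$ and $a_-$, and sends $(b_+,b_-)$ to $(-\tau^{-1}b_-,-\tau b_+)$. On $X$ it is $f_3\mapsto f_1f_2-f_3$. It satisfies $\iota^*\Pl=\Pl^{-1}$ and $\iota\Lambda=\Lambda'$, and
\begin{equation}\label{eq:iota}
\iota T\iota=T^{-1},\qquad\iota U\iota=U^{-1}.
\end{equation}
These relations are immediate on traces. They hold on $Y$ because both sides fix $A$, respectively $B$. We write $\bar\gamma=\iota\gamma\iota$.

\subsection{Coordinates}
Where $a_-\ne0$, we trivialize the torsor by $a_-=1$. Then $A$ is the first matrix of \eqref{eq:AB}, and $B=B_0M$, where $B_0$ is the second matrix of \eqref{eq:AB} and $M\in\mathrm{SL}_2$ commutes with $A$. Let $x=e^y$ be an eigenvalue of $A$, and let $z=e^\eta$ be the corresponding eigenvalue of $M$. Then $(x,z)$ are coordinates on an \'etale double cover of
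$$X^\circ=\{a_+a_-(f_1^2-4)\ne0\}.$$
From $\tr B_0=\kappa+\kappa^{-1}$ and $\tr B_0A=\kappa^{-1}f_1$ we obtain
\begin{equation}\label{eq:chart}
\begin{gathered}
f_1=x+x^{-1},\qquad f_2=\rho(x,\kappa)\,z+\rho(x^{-1},\kappa)\,z^{-1},\\
\zeta:=\frac{b_-}{\kappa a_-}=\frac{z-z^{-1}}{x-x^{-1}},\qquad\Delta=(1-\tau)(1+\tau)^2a_+a_-(x-x^{-1})^2 .
\end{gathered}
\end{equation}
In these coordinates $\Lambda=\{z=\pm1\}$, the braid $T$ is $z\mapsto xz$, and $\iota$ is $z\mapsto\varphi/z$. The form
$$\varpi=d\eta\wedge dy=\frac{df_2\wedge df_1}{2f_3-f_1f_2}$$
is a symplectic form on $X$. It is preserved by $B_3$ and by the sign changes, and it is reversed by $\iota$.

\subsection{The compactification and the bundle}
The closure $\Xb\subset\mathbb P^3$ is a smooth cubic surface. Its boundary $\partial=\partial_1+\partial_2+\partial_3$ is a triangle of lines, along which $\varpi$ has simple poles. We number the lines so that $f_i$ is finite along $\partial_i$. The function $f_1$ defines a conic bundle $\Xb\to\mathbb P^1$ with bisection $\partial_1$ and with fibre $\partial_2+\partial_3$ at infinity, and similarly for $f_2$.

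A \textit{model} is a surface obtained from $\Xb$ by repeatedly blowing up corners of the boundary. The involution $f_3\mapsto f_1f_2-f_3$ is the deck transformation of the projection from a corner. It becomes regular after this corner is blown up, and then exchanges the exceptional curve with $\partial_3$ \cite{EH}. On $X$, each of $T$ and $U$ is such an involution composed with a permutation of coordinates. Consequently every braid, and also $\iota$, extends to a morphism from some model to $\Xb$ that is again a composition of corner blow-ups.

Extend $\Pl$ to $\Xb$ by requiring $\mathrm{div}(a_-)=\overline{\{a_-=0\}}-\partial_2-\partial_3$. Then $\Pl$ has degree $0$ on each $\partial_i$, and $\Pl^2=-2$. The intersection matrix of the boundary components is nondegenerate on $\Xb$, hence on every model. So $\Pl$ is the unique extension with degree $0$ on all boundary components. It is therefore compatible with all our symmetries, and $\mathrm{div}(b_-)=\Lb-\partial_1-\partial_3$.

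The form $\varpi$ reduces the structure group of $\Omega^1(\log\partial)$ to $\mathrm{SL}_2$. A \textit{frame} is a basis $(\lambda,\mu)$ with $\mu\wedge\lambda=\varpi$; an example is $(dy,d\eta)$. Let $\Sp$ be the bundle associated with the Lefschetz representation $J$. We normalize it so that the endomorphisms $\mu\mapsto\lambda$, $\mathrm{diag}(1,-1)$ and $\lambda\mapsto\mu$ act by $\vartheta$, $N-g$ and $\vartheta^\dagger$. For a covector $\nu=p\lambda+q\mu$, the spinor and the operator
$$\s(\nu)=q^ge^{\vartheta p/q}\in\Sp,\qquad\cl(\nu)=p\psi+q\psi^*$$
do not depend on the frame. For $\cl$ this follows from \eqref{eq:cliff}. We define
$$\E=\Pl^{1-g}\otimes\Sp .$$

If $(\lambda,\mu)$ is a frame at a point, then $(\iota^*\lambda,-\iota^*\mu)$ is a frame at its image under $\iota$. We pair the two fibres of $\Sp$ by $\int_J$ in these \textit{matched frames}. The pairing is well defined, because $\vartheta$ and $\vartheta^\dagger$ are self-adjoint for $\int_J$ and $N-g$ is skew-adjoint. We obtain a perfect pairing $(\,,)$ between $\E$ and $\iota^*\E$, with
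\begin{equation}\label{eq:pure}
\big(\s(\nu),\iota^*\s(\nu')\big)=\big(-2\,\nu\wedge\iota^*\nu'/\varpi\big)^g .
\end{equation}

\subsection{Cohomology}
Corner blow-ups preserve $\Omega^1(\log\partial)$, and they do not change the cohomology of $\E$ or of $\E(-\partial)$. Hence $B_3$ acts on these cohomology groups. Let $\HH_{m,w}$ be the part of $H^1(\Xb,\E)$ of type $(m,w)$.

\begin{proposition}\label{prop:dim}
Let $(m,w)\ne(0,0)$. The map $H^1(\E(-\partial))\to H^1(\E)$ is an isomorphism on the parts of type $(m,w)$, and $\dim\HH_{m,w}=\dim\KK$.
\end{proposition}
\begin{proof}
On each $\partial_i$, and on a general fibre of $f_1$, the bundle $\Omega^1(\log\partial)$ is an extension of $\mathcal O$ by $\mathcal O$, and $\Pl$ has degree $0$. So $\E$ is trivial on these curves. The sign changes fix the three corners. They act trivially on the fibres of $\E$ there, because they fix logarithmic frames and the generator $a_-/f_1$ of $\Pl$. It follows that they act trivially on each $H^0(\partial_i,\E)$ and on $H^*(\partial,\E)$. Thus $\E(-\partial)$ and $\E$ have the same cohomology of type $(m,w)$.

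Restriction to the general fibre of $f_1$ shows that $\E(-\partial)$ and $\E^\vee(-\partial)$ have no sections. By Serre duality, the cohomology of type $(m,w)$ is therefore concentrated in degree $1$. The three nontrivial sign changes are conjugate under $B_3$, so they have the same Lefschetz number $\mathrm{Lef}$ on $H^*(\E)$. Hence
$$\dim\HH_{m,w}=\tfrac14\big(\mathrm{Lef}-\chi(\Xb,\E)\big).$$

The bundle $\Omega^1(\log\partial)$ has $c_1=0$ and $c_2=\chi_{\rm top}(X)=6$. As a representation, $J$ is the $g$-th tensor power of $\mathbf 1\oplus\mathbf 1\oplus\mathrm{std}$, so $\ch\Sp=(4-c_2)^g$. Riemann--Roch gives
$$\chi(\Xb,\E)=4^g\big(1-(g-1)^2\big)-6g\,4^{g-1}=-4^g(g^2-g/2).$$

The involution $B\mapsto-B$ fixes the line $\partial_1$, the opposite corner, and two points of $X$. At the two interior points its differential is $-1$, which has trace $0$ on $J$. The corner contributes $4^g/4$ to the holomorphic Lefschetz formula. The line has self-intersection $-1$ and contributes $4^g(\frac12-\frac14)$. So $\mathrm{Lef}=4^g/2$, and the result agrees with \eqref{eq:dim}.
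\end{proof}

Set $c_0=-\big((1-\tau)(1+\tau)^2\big)^{1-g}$. Using the first assertion of the proposition, we define a pairing on the nonzero types by
$$\langle v,v'\rangle=c_0\,\mathrm{Tr}\big((v,\iota^*v')\,\varpi\big),\qquad\mathrm{Tr}\colon H^2(\Xb,\Omega^2)\to\Bbbk .$$
By \eqref{eq:iota},
\begin{equation}\label{eq:inv}
\langle\gamma v,\bar\gamma v'\rangle=\langle v,v'\rangle\qquad(\gamma\in B_3).
\end{equation}

\subsection{Principal parts}
Let $Z=\gamma\Lambda$. A \textit{principal part} along $Z$ is a section of $\E(*Z)/\E$ on $X$. Choose a model on which $\gamma^{-1}$ is regular. We call a principal part \textit{bounded} if it extends to a section of $\E(*\overline Z)/\E$ on this model. We call it \textit{decaying} if it extends with $\E(-\partial)$ in place of $\E$. The connecting homomorphism assigns to a bounded $v$ a class $[v]\in H^1(\E)$, and $[\gamma v]=\gamma[v]$.

For principal parts $v,v'$ along $Z,Z'$, put
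$$\mathcal R(v,v')=c_0\sum_{P\in Z\cap\iota Z'}\Res_P\,\Res_Z\;(v,\iota^*v')\,\varpi .$$
The set $Z\cap\iota Z'$ is finite, because $\Pl$ has degree $-1$ on the components of $\overline Z$ and degree $+1$ on those of $\overline{\iota Z'}$.

\begin{lemma}\label{lem:local}
Let $v,v'$ be bounded and of the same nonzero type, and suppose that one of them is decaying. Then $\langle[v],[v']\rangle=\mathcal R(v,v')$.
\end{lemma}
\begin{proof}
The cup product comes from the local cohomology of $\Omega^2$ supported on $\overline Z\cap\overline{\iota Z'}$. Its trace is therefore the sum of the local residues; this fixes our sign convention for $\mathrm{Tr}$. It remains to check that the two closures do not meet on the boundary.

We may assume that the curves are $\Lambda$ and $\delta\Lambda'$ for a braid $\delta$. They meet the boundary only at non-corner points of $\partial_2$ and $\delta\partial_2$ respectively. So suppose that $\delta\partial_2=\partial_2$. A regular function on $X$ that is finite along $\partial_2$ is constant on the fibres of $f_2$. Hence $\delta$ acts on $f_2$ by an affine map preserving the critical values $\pm2,\pm(\kappa+\kappa^{-1})$, that is, by a sign. Then $\delta\Lambda'\subset\Lambda\cup\Lambda'$. These four lines have distinct points at infinity, which proves the claim.
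\end{proof}

\section{Tautological classes as principal parts}\label{S:dict}

\subsection{Wilson and Hecke operators on the surface}
Let $\Xi_i$ be the Hamiltonian vector field of $f_i$, for $i=1,2$. In coordinates, the Hamiltonian field of a function $h$ is $h_y\partial_\eta-h_\eta\partial_y$. We lift $\Xi_1$ to $Y$ as the field that fixes $A$ and moves $B$ by $B(A-A^{-1})$. We lift $\Xi_2$ as $S_*\Xi_1$, which fixes $B$. The lifts define Lie derivatives $\mathfrak L_i$ on $\E$. Consider the operators
$$\Op_i=f_i+\cl(df_i)+\tfrac12\omega\,\mathfrak L_i ,$$
with coefficients in $H^*(C)$. They act on principal parts, and by construction $S\,\Op_1=\Op_2\,S$.

In the coordinates $(x,z)$ and the frame $(dy,d\eta)$, write $v=\big(a_-(x-x^{-1})\big)^{1-g}v^\flat$. For a principal part $v$ along $T^k\Lambda$, we define its \textit{transform}
$$\widehat v(x,n)=\sum_\pm\Res_{z=\pm x^k}z^{-n}\,v^\flat\,\frac{dz}{z}\qquad(n\in\ZZ).$$
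The values with $n>0$ already determine $v$.

\begin{proposition}\label{prop:ops}
We have $\widehat{Tv}=L\widehat v$, $\widehat{\Op_1v}=\W\widehat v$ and $\widehat{\Op_2v}=\He\widehat v$.
\end{proposition}
\begin{proof}
The braid $T$ substitutes $\eta-y$ for $\eta$, and so acts on $J$ by $e^{-\vartheta}$. This gives the first formula. The transform carries $\partial_\eta$ to $n$ and $z$ to $e^{-\partial_n}$. For $h=f_i$, the Lie derivative acts on $v^\flat$ by
\begin{equation}\label{eq:Lie}
\Xi_i+h_{yy}\vartheta-h_{y\eta}(N-g)-h_{\eta\eta}\vartheta^\dagger+(1-g)\,\Xi_i\log\big(a_-(x-x^{-1})\big).
\end{equation}
For $i=1$ the last term vanishes, and $\Op_1$ becomes $h+h'\psi+\frac12(nh'+\vartheta h'')\omega=\W$.

Now let $h=f_2$. By \eqref{eq:He} and \eqref{eq:chart}, the operator $\He$ corresponds to
$$h\big(y+\psi+\tfrac12\omega\partial_\eta,\ \eta+\psi^*-\tfrac12\omega\partial_y,\ \kappa e^{(1-g)\omega}\big),$$
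with $\psi,\partial_\eta$ placed on the left and $\psi^*,\partial_y$ on the right. We expand this using \eqref{eq:cliff}. The terms of degree at most one on $C$ give $h+\cl(dh)$. The coefficient of $\frac12\omega$ is
$$\Xi_2+h_{yy}\vartheta-h_{y\eta}(N-g)-h_{\eta\eta}\vartheta^\dagger+(1-g)(h_{y\eta}+2\kappa h_\kappa).$$
The field $\Xi_2$ fixes $b_-$, and $a_-=b_-/(\kappa\zeta)$. So this coefficient agrees with \eqref{eq:Lie} provided that
$$h_{y\eta}+2\kappa h_\kappa=-h_y\coth\eta-2h_\eta\coth y .$$
With $\kappa=e^{-s}$ we have $h=2\cosh s\cosh\eta+2\sinh s\coth y\sinh\eta$. Both sides are then equal to
$$-2\sinh s\cosh\eta\,(2+\sinh^{-2}y)-4\cosh s\coth y\sinh\eta .\qedhere$$
\end{proof}

\subsection{The principal part of a tautological class}
The structure sheaf of $\M$ will correspond to the principal part
$$o=2^{-g}\,b^g\,a_-^{1-g}\,\frac{\s(d\zeta)}{\zeta}$$
along $\Lambda$, which has type $(1,0)$. At $z=b=\pm1$ we have $d\zeta=2b\,d\eta/(x-x^{-1})$. Hence $\widehat o=1$ for odd $n$ and $\widehat o=0$ for even $n$.

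For $F\in R$, let $v_F$ be obtained by applying to $o$ the corresponding polynomial in the components of $\Op_1$. Set $v_{L^kF}=T^kv_F$. By Proposition \ref{prop:ops}, for every $G\in L^kR$ we have $\widehat{v_G}=G$ for odd $n$. If $G$ has weight $w$, then $v_G$ has type $(1,w)$.

\begin{lemma}\label{lem:window}
The map $F\mapsto v_F$ is a bijection from $R$ onto the principal parts along $\Lambda$ that are odd under $B\mapsto-B$. The principal part $v_F$ is bounded if and only if $F$ has length at most $2g-2$. It is decaying if $F$ has length at most $2g-3$.
\end{lemma}
\begin{proof}
It suffices to work on the component $b=1$ of $\Lambda$, an affine line with coordinate $f_1$. Along it, $(df_1,\frac12d\zeta)$ is a frame and $\Xi_1\zeta=2$. For $I\subset\{1,\dots,2g\}$, let $W_I$ and $\cl_I$ denote the products of the corresponding components. The monomial $W_0^iW_\omega^lW_I$ gives a pole of order $l+1$, whose leading term is a nonzero multiple of
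\begin{equation}\label{eq:lead}
f_1^{\,i}\,a_-^{1-g}\,\zeta^{-l-1}\cl_I(df_1)\,\s(d\zeta).
\end{equation}
These terms form a basis of all possible leading terms. This proves bijectivity.

At the point at infinity of the line, $r=1/f_1$ and $s=\zeta/r$ are local equations of $\partial_2$ and $\Lb$, and $ra_-$ generates $\Pl$. Since $d\zeta=r(ds+s\,dr/r)$, the principal part $o$ is $r^{2g-2}$ times a bounded one. The form $r\,df_1$ and the field $r\,\Xi_1$ are logarithmic, so each component of $\Op_1$ lowers the order in $r$ by at most one. This proves that the length bounds are sufficient.

Conversely, \eqref{eq:lead} is a unit multiple of $r^{2g-2-i-l-|I|}s^{-l-1}\cl_I(dr/r)\,\s(ds)$, and the vectors $\cl_I(dr/r)\,\s(ds)$ form a local basis of $\Sp$. So the leading term of a bounded principal part involves only monomials of length at most $2g-2$. We subtract these and induct on the order of the pole.
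\end{proof}

\subsection{Comparison of the pairings}
\begin{proposition}\label{prop:pair}
Let $F\in L^kR$ and $G\in L^lR$ have the same weight, with $k+l\neq0$. Suppose that both have length at most $2g-2$, and that one has length at most $2g-3$. Then $\langle[v_F],[v_G]\rangle=\chi_t(FG)$.
\end{proposition}
\begin{proof}
By Lemmas \ref{lem:local} and \ref{lem:window}, we must compute $\mathcal R(v_F,v_G)$. Put $\beta=\varphi x^{-k-l}$. The two curves are $T^k\Lambda=\{z=\pm x^k\}$ and $\iota T^l\Lambda=\{z=\pm\varphi x^{-l}\}$.

We first check that they meet only in $X^\circ$. We have $a_-\ne0$ on the first curve and $a_+\ne0$ on the second. The function $\zeta\circ T^{-k}$ vanishes on the first curve and equals $\pm(\beta-\beta^{-1})/(x-x^{-1})$ on the second. This is nonzero at $x=\pm1$, where $\beta'/\beta=-2\frac{1+\tau}{1-\tau}-k-l\ne0$. Hence the intersection points correspond to the solutions $x\neq\pm1$ of $\beta^2=1$, taken up to $x\mapsto x^{-1}$.

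The frame matched with $(dy,d\eta)$ is $(dy,d\eta-\frac{\varphi'}{\varphi}dy)$. So \eqref{eq:chart} gives
$$c_0\,(v_F,\iota^*v_G)=-\Delta^{1-g}\int_Jv_F^\flat(x,z)\,v_G^\flat(x,\varphi/z)\,e^{\vartheta\varphi'/\varphi}.$$
The rational function $-\sum_{n>0\text{ odd}}G(x,n)z^n$ vanishes at $z=\infty$. By the residue theorem it has the same transform as $v_G$ for $n>0$, so it represents $v_G^\flat$. Substituting it and taking the residue along $T^k\Lambda$, we obtain the form $-\Omega_{FG}$ of \eqref{eq:Om}. Therefore
$$\mathcal R(v_F,v_G)=-\frac12\sum_{\beta^2=1,\ x\ne\pm1}\Res\,\Omega_{FG}.$$

The form $\Omega_{FG}$ is regular at $x=0,\infty$. Indeed, the coefficients of $L^{-k-l}FG$ have degree at most $4g-4$ in $x^{\pm1}$, which is the degree of $\Delta^{g-1}$, and $\beta$ tends to $0$ or $\infty$. So the remaining poles are $\pm1$ and $\pm\kappa^{\pm1}$. Since $FG$ has weight $0$, the form is invariant under $x\mapsto-x$. The claim now follows from the residue theorem and Proposition \ref{prop:res}.
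\end{proof}

\begin{theorem}\label{thm:iso}
For each $w\in\ZZ/2$ there is a unique isomorphism $\KK\cong\HH_{1,w}$ that sends $F$ to $[v_F]$ for every $k$ and every $F\in L^kR$ of weight $w$ and length at most $2g-2$. It identifies $\chi_t(FG)$ with $\langle\,,\rangle$, and multiplication by $L$ with $T\colon\HH_{1,w}\to\HH_{1,w+1}$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:span}(ii), $\KK$ has a basis $G_i$ of elements of weight $w$, positive level, and length at most $2g-3$. By Proposition \ref{prop:pair}, the classes $[v_{G_i}]$ have the same Gram matrix as the $G_i$. This matrix is invertible, so by Proposition \ref{prop:dim} these classes form a basis of $\HH_{1,w}$. This defines an isometry $\Psi$.

Let $F$ be as in the statement. If $k>0$, pairing with the $G_i$ shows that $\Psi(F)=[v_F]$. For arbitrary $k$, we pair instead with the elements of level greater than $|k|$ and length at most $2g-3$, which span by Lemma \ref{lem:span}(ii). The last assertion follows from $v_{LF}=Tv_F$.
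\end{proof}

Combining this with Lemma \ref{lem:local}, we obtain a formula for the matrix coefficients of every braid, on a spanning set of $\KK$.

\begin{corollary}\label{cor:coeff}
Let $F\in L^kR$ and $G\in L^lR$ have weights $w',w$ and length at most $2g-3$. If $\gamma\in B_3$ satisfies $\gamma(1,w)\equiv(1,w')$ modulo $2$, then
$$\chi_t(F\cdot\gamma G)=\mathcal R(v_F,\gamma v_G).$$
\end{corollary}

\section{Proofs of the main theorems}\label{S:proofs}

\subsection{The mirror of a tautological class}
The braid $S$ preserves $\HH_{1,1}$, so it acts on $\KK$ by Theorem \ref{thm:iso}. Sections of $\E$ have $\mathbb G_m$-weight $1-g$, whence $S^2=(-\tau)^{g-1}$.

\begin{proposition}\label{prop:WH}
The operator $S$ satisfies \eqref{eq:WH}.
\end{proposition}
\begin{proof}
Suppose first that $j$ is even. The map $U^{-1}$ fixes $B$, and on $\Lambda$ it multiplies $a_-$ by $\kappa^{-1}b$. Since $o$ is a constant multiple of $b^ga_-^{2-2g}\s(db_-)/b_-$, we get $Uo=\tau^{g-1}o$. Hence
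$$S\,\Op_1^j\,T^{-1}o=\Op_2^j\,TUo=\tau^{g-1}\Op_2^j\,To .$$
This is a bounded principal part along $T\Lambda$ with transform $\tau^{g-1}\He^j(L)$. By Lemma \ref{lem:window}, the components of $\He^j(L)$ lie in $LR$ and have length at most $2g-2$. Theorem \ref{thm:iso} now gives the second formula of \eqref{eq:WH}.

Now let $j$ be odd. The operator $\Op_2$ is self-adjoint for $\mathcal R$. For the term $\mathfrak L_2$, this holds because $\iota$ reverses $\Xi_2$ and exact forms have no residue. For the term $\cl(df_2)$, it holds because $p\psi+q\psi^*$ is adjoint to $p\psi-q\psi^*$ under $\int_J$. Take $G\in L^kR$ of weight $1$ and length at most $2g-3$, and put $v=\Op_2^jv_G$. By Corollary \ref{cor:coeff},
$$\chi_t(G\cdot S\W_j)=\mathcal R(v_G,\Op_2^jSo)=\mathcal R(v,So).$$

From $S^{-1}(A,B)=(\mathbf cB,A^{-1})$ we find
$$\iota^*So=2^{-g}a^g(-b_+)^{1-g}\,\frac{\s(d\tilde\zeta)}{\tilde\zeta},\qquad\tilde\zeta=\frac{a_+}{\kappa b_+},$$
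where $\s$ is read in the matched frame. Consider the component $a=1$ of $\{a_+=0\}$, which is $x=\kappa^{-1}$. On it we have $b_+=(\tau^{-1}-1)z$ and $d\tilde\zeta=\frac{2\kappa}{(1+\tau)z}\,dy$. So the principal part along this component is
$$2^{-g}\Big(\frac{-2\kappa\tau}{(1-\tau^2)z^2}\Big)^{g-1}\frac{\vartheta^g}{g!}\cdot\frac1{y+\log\kappa}.$$
We pair it with $v$, using $x-x^{-1}=(1-\tau)/\kappa$ and $\int_J\vartheta^g/g!=(-2)^g$. The contribution to $\mathcal R(v,So)$ is
$$\frac{(2\tau^2)^{g-1}}{(1-\tau^2)^d}\;\widehat v\,\big|_{x=\kappa^{-1},\;n=2g-2,\;\psi=0}.$$
The component $a=-1$ contributes the same amount, since $v$ and $So$ have the same type. Finally, $\widehat v=\He^jG$ by Proposition \ref{prop:ops}. Comparing with \eqref{eq:Hj}, we get $\chi_t(G\cdot S\W_j)=2^{-g}\tau^{2g-2}\chi_t(G\cdot\He_j)$. The classes $G$ span $\KK$, so the first formula follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:S}}
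Formulas \eqref{eq:WH} and $S^2=(-\tau)^{g-1}$ determine $S$ on the generators of Lemma \ref{lem:gen}. By the same lemma, their images lie in $\KK_1$. So $S$ is an automorphism of $\KK_1$, and it is unique. Part (i) is \eqref{eq:inv}, since $\bar S=S^{-1}$. For (ii), the group $B_3^0$ acts on $\HH_{1,0}\cong\KK$, and its generators $T^2$ and $U=T^{-1}ST^{-1}$ preserve $\KK_0$.

For (iii), let $P$ be a smooth Hitchin fibre with spectral curve $\widetilde C$. Let $\mathrm{res}\colon\KK_1\to H^*(P)$ be the restriction at $\kappa=1$. On $P\times C$ the universal bundle is the direct image of a Poincar\'e line bundle, and Grothendieck--Riemann--Roch gives $\W=2-\theta\omega$. The ring $H^*(\M)^\Gamma$ is generated by the components of $\hat y^2$ \cite{HT2}, so the image of $\mathrm{res}$ is $\CC[\theta]/(\theta^{d+1})$. Pushing forward to the Hitchin base gives
$$(1-\tau^2)^d\chi_t(FG)\big|_{\kappa=1}=\int_P\mathrm{res}\,F\cdot\mathrm{res}\,G .$$
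The kernel of $\mathrm{res}$ is the radical of this form. By (i), $S$ therefore descends to $\CC[\theta]/(\theta^{d+1})$.

The part of $\Sigma_j$ over $P$ is an \'etale cover of $\widetilde C^j$. The canonical bundle of $\widetilde C$ is the pullback of $K^2$, so the factor $K^{1/2}$ cancels the relative Todd class of $\widetilde C\to C$. Hence $\mathrm{res}\,\He_j$ is homogeneous of degree $2d$ on $P\times C^j$. Take $j=2g-3$ in \eqref{eq:WH} and compare the coefficients of $\omega^{\boxtimes i}\boxtimes1^{\boxtimes(j-i)}$. This shows that $S\theta^i$ is a multiple of $\theta^{d-i}$ for $i\le2g-3$. Since $S^2$ is a nonzero scalar, the same holds for $i\ge g$, and thus for all $i$. The case $j=0$ of \eqref{eq:WH} gives $Se^{-\theta}=e^\theta$, which fixes the constants. \qed

\subsection{Proof of Theorem \ref{thm:V}}
By Corollary \ref{cor:coeff}, $\chi_t(\V_{p/q})=\mathcal R(o,\gamma o)$. We have $\gamma^{-1}\iota=\iota\bar\gamma^{-1}$ and $\bar\gamma^{-1}=\gamma_m\cdots\gamma_1$. Let $a'_\pm,b',b'_\pm$ be the coordinates of $(A',B')=\bar\gamma^{-1}(A,B)$. Then
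$$\iota^*\gamma o=2^{-g}\,b'^g\,(a'_+)^{1-g}\,\frac{\s(d\zeta')}{\zeta'},\qquad\zeta'=-\frac{\kappa b'_+}{a'_+},$$
again in the matched frame.

The component $b=1$ of $\Lambda$ is parametrized by \eqref{eq:AB}. Along it, $\varpi=\frac12(\kappa+\kappa^{-1})\,d\zeta\wedge da$. By \eqref{eq:pure}, the residue of $(o,\iota^*\gamma o)\varpi$ along this component is
$$-\frac12\,b'^g\left(\frac{-\partial_a\zeta'}{(\kappa+\kappa^{-1})a'_+}\right)^{g-1}\frac{d\zeta'}{\zeta'} .$$
Its residue at a root of $b'_+=B'_{12}$ is
$$-\frac12\,b'^g\left(\frac{\tau\,\partial_ab'_+}{(1+\tau)(a'_+)^2}\right)^{g-1}.$$
This also holds at a multiple root, where the residue vanishes because $g\ge2$. The component $b=-1$ contributes the same amount, by the symmetry $B\mapsto-B$. Multiplying by $2c_0$, and substituting $b'=\kappa B'_{11}$ and $a'_+=A'_{12}$, we obtain the stated formula. \qed

\end{document}
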